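\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\hh}{\hat h}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ii}{\mathfrak{i}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\newcommand{\pruf}{\noindent\textbf{Proof}: }
\newcommand{\fin}{$\blacksquare$\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lema}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
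\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\title[Lehmer's problem with one supersingular place]{Lehmer's problem on abelian varieties with one supersingular place and applications to Hecke eigencomponents on modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
David and Hindry conjectured that a non-torsion point of degree $D$ on a simple abelian variety of dimension $g$ has N\'eron--Tate height at least $cD^{-1/g}$. They obtained the exponent $1/g+\eps$ in the presence of complex multiplication. We obtain the same exponent for abelian varieties with maximal monodromy, in every dimension, as soon as there is one place of supersingular reduction. This covers a positive proportion of the hyperelliptic Jacobians of each genus. It also gives a lower bound, optimal up to $\eps$, for the height of the $f$-component of a divisor on $X_0(N)$, where $N$ is squarefree and $f$ is a newform annihilated by some Hecke operator $T_p$.
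\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be an abelian variety of dimension $g$ over a number field $K$, let $L$ be a symmetric ample line bundle on $A$, and let $\hh$ be the associated N\'eron--Tate height. When $A$ is the Jacobian of an arithmetic surface and $L$ comes from the theta divisor, the Faltings--Hriljac formula identifies $-\hh$, up to normalization, with an Arakelov self-intersection. For the modular curve $X_0(N)$, Menares \cite{Men} made the Hecke operators act on Bost's arithmetic Chow group. He split the self-intersection of the dualizing sheaf accordingly and expressed its cuspidal components through heights of Heegner points. The Hodge index theorem gives the sign of numbers of this kind. In this paper we study how close to zero they can be when the field of definition grows.

This is Lehmer's problem. Suppose that $A$ is geometrically simple. David and Hindry \cite{DH} conjectured that
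\begin{equation}\label{conj}
\hh(x)\ge c\,[K(x):K]^{-1/g}
\end{equation}
for every non-torsion point $x\in A(\Kb)$, with $c>0$ independent of $x$. The division points of a fixed point show that the exponent cannot be improved.

Dobrowolski's method \cite{Do} applies when Frobenius lifts to an endomorphism at many primes. For varieties with complex multiplication it gives \eqref{conj} up to logarithmic factors. This is due to Laurent \cite{La} for $g=1$ and to David and Hindry in general, and Carrizosa \cite{Ca} proved a version relative to the torsion field. For arbitrary $A$, the exponent in Masser's bound \cite{Ma} grows linearly with $g$. Plessis and Sahoo \cite{PS} obtain the exponent $2$ under a hypothesis of bad reduction. Very recently, Mello \cite{Mel} reached the exponent $1+o(1)$ for elliptic curves with one supersingular prime. As far as we know, no exponent smaller than $1$ has been published for a simple abelian variety without complex multiplication.

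We say that $A$ has \emph{maximal monodromy} at the prime $p$ if $E:=\End(A_{\Kb})\otimes\Q$ is a totally real field and the Lie algebra of the image of Galois in $GL(V_pA)$ is
\begin{equation}\label{lie}
\Q_p\cdot\mathrm{id}\ \oplus\ \bigoplus_{\lambda|p}\mathfrak{sp}(V_\lambda).
\end{equation}
Here $V_pA=\bigoplus V_\lambda$ is the decomposition of the Tate module over the places of $E$, and $\mathfrak{sp}(V_\lambda)$ is the symplectic Lie algebra over $E_\lambda$ defined by a polarization. Such an $A$ is geometrically simple. The condition holds for all $p$ if $E$ is totally real of degree $g$ (Ribet \cite{Ri2}), and also if $E=\Q$ and $g$ is odd, $2$ or $6$ (Serre \cite{Se1}). Our main result is the following.

\begin{thm}\label{main}
Suppose that $A$ has good supersingular reduction at a place $v$ of $K$ above $p$, and maximal monodromy at $p$. Let $F/K$ be a Galois extension, possibly infinite, which is unramified at $v$ and in whose Galois group some positive power of the Frobenius at $v$ is central. For every $\eps>0$ there is a constant $c>0$ such that
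\[
\hh(x)\ge c\,[F(x):F]^{-\frac1g-\eps}
\]
for every non-torsion point $x\in A(\Kb)$.
\end{thm}

The choice $F=K$ gives \eqref{conj} up to $\eps$. One may also take for $F$ the field generated by the torsion points of order prime to $p$ and by all abelian extensions of $K$ unramified at $v$. David and Hindry formulated a finer conjecture in terms of an obstruction index, and it follows as well, up to $\eps$.

\begin{cor}\label{obstruction}
Keep the hypotheses of Theorem \ref{main}. For every $\eps>0$ there is $c>0$ with the following property. If a nonzero section of $L^\delta$ defined over $F$ vanishes at a non-torsion point $x$, then $\hh(x)\ge c\,\delta^{-1-\eps}$.
\end{cor}

It matters that only one place is required. When $E=\Q$ and $g\ge2$, heuristics of Lang--Trotter type predict only finitely many supersingular places. One such place, on the other hand, can be imposed by a congruence. Take $p\equiv-1 \bmod 4g+2$. The curve $y^2=x^{2g+1}+1$ is a quotient of the Fermat curve of degree $p+1$, so it is supersingular modulo $p$. Consider the curves $y^2=P(x)$, with $P\in\Z[x]$ monic of degree $2g+1$ and congruent to $x^{2g+1}+1$ modulo $p$. Outside a thin set, their Jacobians have maximal monodromy at $p$ with $E=\Q$, by A'Campo's theorem \cite{AC} and Hilbert irreducibility (\cite{Se2}, 10.6). Hence Theorem \ref{main} applies to a positive proportion of the curves $y^2=P(x)$ in every genus.

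The proof has two parts. First, a set $S$ of points of height at most $|S|^{-1/g-\eps}$ on a simple abelian variety cannot satisfy many deep congruences (Proposition \ref{criterion}). This rests on a counting result for small points (Lemma \ref{count}), a statement of the type proved by Galateau \cite{Ga} under a hypothesis on ordinary primes. We avoid that hypothesis by using the inseparability of multiplication by $\ell$ modulo $\ell$. The comparison of Hilbert functions and the induction on subvarieties are modelled on the work of Amoroso and Viada \cite{AV}.

Second, we build a forbidden set out of the points $p^kx$ and their conjugates. The iterates of a lift of Frobenius satisfy deeper and deeper congruences, as is classical for $z\mapsto z^p$. Mello's theorem shows that one supersingular prime is enough when $g=1$. The main difficulty here is that multiplication by $p^k$ may identify many conjugates of $x$, and there is no other prime to turn to. We deal with this by passing to an isogenous variety defined over a layer of the $p$-division tower (Proposition \ref{kummer}). If that layer is high, inertia takes the place of Frobenius. This dichotomy goes back to Amoroso and Dvornicich \cite{AD}. Its use in division towers, together with the centrality of a supersingular Frobenius, is due to Habegger \cite{Ha}.

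We now return to modular curves. Let $N$ be squarefree and let $f\in S_2(\Gamma_0(N))$ be a newform whose coefficient field has degree $d_f$. For a divisor $Z$ of degree zero on $X_0(N)_{\overline\Q}$, let $Z_{[f]}$ be its component in $J_0(N)(\overline\Q)\otimes\Q$ along the Galois orbit of $f$.

\begin{thm}\label{modular}
Suppose that $T_pf=0$ for some prime $p\nmid N$. For every $\eps>0$ there is $c>0$ such that every divisor $Z$ of degree zero, defined over a number field of degree $D$, satisfies
\[
Z_{[f]}=0\qquad\text{or}\qquad h_{NT}\big(Z_{[f]}\big)\ge c\,D^{-\frac1{d_f}-\eps}.
\]
The exponent $1/d_f$ cannot be lowered.
\end{thm}

We do not remove the $\eps$, nor the hypotheses on the reduction and the monodromy, and we make no claim about the dependence of $c$ on $A$ or $N$.

\section{Congruences on finite sets of points}

\subsection{Ranks modulo $p^u$}

Let $p$ be any prime and let $O$ be the ring of integers of $\C_p$, with $\ord p=1$. For a rational number $u>0$, we denote by $p^u$ any element of valuation $u$. Let $S$ be a finite set and $\cM\subset O^S$ a finitely generated submodule. We define $\rk_u\cM$ as the least number of generators of the image of $\cM$ in $(O/p^u)^S$. It equals the number of elementary divisors of $\cM$ of valuation less than $u$, so it is nondecreasing in $u$. If $\cM$ is contained modulo $p^u$ in a submodule of $O^S$ with $R$ generators, then $\rk_u\cM\le R$.

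For a finite set $S\subset\PP^\nu(O)$, choose unimodular coordinates for each point. Let $\cM_m(S)\subset O^S$ be the module of values of the forms of degree $m$ over $O$. For a finite set $S$ of $O$-points of a quasi-projective $O$-scheme, let $\cM(S)\subset O^S$ be the algebra of values of the functions that are regular on an affine open set containing $S$. This is a finite $O$-algebra, independent of the open set. We put
\[
\rho(S,m,u):=\rk_u\cM_m(S),\qquad \rho(S,u):=\rk_u\cM(S).
\]
Dividing by a linear form that takes unit values on $S$, we see that $\rho(S,m,u)\le\rho(S,u)$, with equality for large $m$. Listing a point several times changes neither number. The function $\rho(S,u)$ is subadditive in $S$. It is additive for the partition of $S$ into residue classes, because $\cM(S)$ is the product of its local factors.

\begin{lema}\label{power}
For a finite set $S\subset\PP^\nu(O)$ and an integer $t\ge1$, we have that
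\[
\rho(S,tm,tu)\le(2t)^\nu\rho(S,m,u),\qquad \rho(S,tu)\le(2t)^\nu\rho(S,u).
\]
\end{lema}

\pruf Let $J_{m,u}$ be the space of reductions, over the residue field, of the forms of degree $m$ whose values on $S$ are divisible by $p^u$. By the theory of elementary divisors, its codimension is $\rho(S,m,u)$. Fix a monomial order, and call an exponent of degree $m$ \emph{missing} if it is not the leading exponent of an element of $J_{m,u}$. There are $\rho(S,m,u)$ missing exponents.

Every exponent $b$ of degree $tm$ is a sum of $t$ exponents $a$ of degree $m$ with $|b_i-ta_i|<t$ for all $i$: list the variables of the monomial in order, with multiplicity, and deal them into $t$ piles. If none of these $t$ exponents is missing, then $b$ is the leading exponent of a product of $t$ elements of $J_{m,u}$. Such a product lies in $J_{tm,tu}$. Each missing $a$ affects at most $(2t)^\nu$ exponents $b$. This proves the first inequality, and the second follows by taking $m$ large. \fin

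\subsection{Pull-back and push-forward}

Let $\cA$ be an abelian scheme of relative dimension $g$ over $O$.

\begin{lema}\label{pullback}
Let $\phi:\cA\to\cA'$ be an isogeny and $S\subset\cA'(O)$ a finite set. Then $\rho(\phi^{-1}S,u)\le(\deg\phi)\,\rho(S,u)$.
\end{lema}

\pruf The ring $\cM(S)$ is semilocal and $\phi$ is finite flat. So the inverse image of the closed subscheme $\mathrm{Spec}\,\cM(S)$ is the spectrum of a free $\cM(S)$-module of rank $\deg\phi$. This module surjects onto $\cM(\phi^{-1}S)$. \fin

\begin{lema}\label{pushforward}
Let $k\ge j\ge1$ be integers.
\begin{enumerate}
\item If $y,y'\in\cA(O)$ are congruent modulo $p^u$ with $u=p^{j-k}$, then $p^ky\equiv p^ky'$ modulo $p^j$.
\item For every finite set $S\subset\cA(O)$, we have that $\rho([p^k]S,j)\le(2j)^g\rho(S,p^{j-k})$.
\end{enumerate}
\end{lema}

\pruf Let $z_1,\dots,z_g$ be coordinates on the formal group, and put $l=k-j$. The map $[p^k]$ multiplies the invariant differentials by $p^k$. Hence, if $h\in O[[z]]$ and $h\circ[p^k]=\sum a_bz^b$, then
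\begin{equation}\label{derivative}
b_i\,a_b\in p^kO\qquad\text{for all $b$ and $i$.}
\end{equation}
For $k=1$, this shows that $[p]$ takes a point of valuation $u$ to a point of valuation at least $\min(pu,1+u)$. Starting from $p^{-l}$, we reach valuation at least $1$ after $l$ steps, and each further step adds at least $1$. This proves (1).

For (2) we may suppose that $S$ lies in one residue class and, after a translation, in the formal group. By \eqref{derivative}, the series $h\circ[p^k]$ is congruent modulo $p^j$ to a series in $z_1^{p^l},\dots,z_g^{p^l}$. Let $S'\subset O^g$ be the family of values of these $g$ functions on $S$. Using Lemma \ref{power}, we obtain that
\[
\rho([p^k]S,j)\le\rho(S',j)\le(2j)^g\rho(S',1).
\]
The module $\cM(S')$ is spanned by coordinatewise $p^l$-th powers of elements of $\cM(S)$. Raising to the power $p^l$ is a ring homomorphism $O/p^{p^{-l}}\to O/p$. Therefore $\rho(S',1)\le\rho(S,p^{-l})$. \fin

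\subsection{The product formula}\label{global}

We return to $A/K$. Replacing $L$ by a power, we suppose that its rigidified extension over the locus of good reduction is very ample and normally generated. Let $A\subset\PP^\nu$ be the corresponding embedding. At each good place we compute $\rho(\cdot,m,u)$ with a basis of integral sections. For a reduced closed subset $X\subset A_{\Kb}$, let $H(X,m)$ be the rank of the restriction of $H^0(A_{\Kb},L^m)$ to $X$. Until the end of Section \ref{small}, the constants implied by $\ll$ depend only on $A$, $L$ and $K$.

Let $w$ be a place of $K$ above $p$, induced by an embedding $K\to\C_p$. The extensions $\iota:\Kb\to\C_p$ of this embedding form a torsor under $\Gal(\Kb/K)$. We call them the \emph{embeddings above $w$} and give them the invariant probability measure.

\begin{prop}\label{product}
There is a constant $C_1$ with the following property. Let $m$ and $t$ be positive squares, and let $S\subset A(\Kb)$ be a nonempty finite set of points of height at most $1/(tm)$. Let $w$ be a place of good reduction. Suppose that $\rho(\iota S,m,u)\le R$ for a set of embeddings above $w$ of measure at least $\kappa$, and that $\kappa tu\ge C_1\log(2tm)$. Then
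\[
H(S,tm)\le2(2t)^\nu R.
\]
\end{prop}

\pruf We endow $L$ and its powers with their canonical metrics (\cite{BG}, 9.5). At good places these are the model metrics. Sums over places carry the usual weights for absolute heights. Call $\sum\log\sup\|s\|$ the size of a nonzero section $s$.

Write $tm=n^2$ and fix $0\ne s\in H^0(A,L)$. The section $[n]^*s$ of $L^{tm}$ has the same size as $s$. The theta group of $L^{tm}$ acts through translations by torsion points, so it preserves sizes. It acts irreducibly on $H^0(A_{\Kb},L^{tm})$ (\cite{Mu}, \S1, Theorem 2). Hence this space is spanned by sections of size $\ll1$.

Put $H=H(S,tm)\ll(tm)^g$. We choose such sections $s_1,\dots,s_H$ and points $y_1,\dots,y_H\in S$ with $\Delta:=\det(s_i(y_j))\ne0$. The product formula gives
\begin{equation}\label{lower}
\sum\log\|\Delta\|=-tm\sum_j\hh(y_j)\ge-H.
\end{equation}
At each place, $\|\Delta\|$ is at most $\prod_i\sup\|s_i\|$, multiplied by $H!$ if the place is archimedean.

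Suppose that $H>2(2t)^\nu R$, and let $\iota$ be an embedding as in the statement. Scale the $s_i$ to have supremum norm $1$ at $\iota$; they are then integral. By Lemma \ref{power}, the matrix $(s_i(y_j))$ is congruent modulo $p^{tu}$ to an integral matrix of rank at most $H/2$. So the bound for $\|\Delta\|$ at $\iota$ improves by a factor $p^{-tuH/2}$. The place $w$ has weight at least $1/[K:\Q]$. Comparing with \eqref{lower}, we find $\kappa tuH\ll H\log(2tm)$, which is impossible if $C_1$ is large. \fin\begin{lema}\label{inseparable}
Let $w$ be a good place with $K_w=\Q_\ell$ and $\ell$ odd. For every finite set $S\subset A(\Kb)$ and every $\iota$ above $w$, we have that $\rho(\iota[\ell]S,m,1)\le H(S,\ell m)$.
\end{lema}

\pruf On the special fiber, $[\ell]$ is the composite of Frobenius and the Verschiebung $V$. The line bundle $V^*L\otimes L^{-\ell}$ is killed by $\ell$ and is symmetric, so it is trivial. Hence, for every section $s$ of $L^m$ over $\Z_\ell$, there is a section $s'$ of $L^{\ell m}$ over $\Z_\ell$ with $[\ell]^*s\equiv(s')^\ell\bmod\ell$. The module $\cM_{\ell m}(\iota S)$ is free of rank $H(S,\ell m)$. Modulo $\ell$, the value vectors of all the $[\ell]^*s$ lie in the span of the $\ell$-th powers of a basis. \fin

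\section{Small points on simple abelian varieties}\label{small}

In this section $A$ is any geometrically simple abelian variety, and $L$ is as in Section \ref{global}. Our aim is the following statement.

\begin{prop}\label{criterion}
Let $w$ be a place of good reduction and let $\eps,\kappa\in(0,1)$. There is $\beta>0$ with the following property. Let $M\ge2$, let $u\ge\eps\log M$, and let $S\subset A(\Kb)$ be a nonempty set of at most $M^g$ points, all of height at most $M^{-1-\eps}$. Then the embeddings $\iota$ above $w$ such that $\rho(\iota S,u)\le\beta|S|$ form a set of measure less than $\kappa$.
\end{prop}

The proof is given at the end of the section. In view of Proposition \ref{product}, we need to show that a set of small points has nearly maximal Hilbert function. The facts on Hilbert functions that we use are in the appendix.

\subsection{Divisors through small points}

\begin{lema}\label{cut}
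There is an integer $B\ge1$ with the following property. Let $\delta\ge1$ and $Q\ge B+\log\delta$ be integers, and let $1\le d<g$. Let $X$ be a union of $d$-dimensional irreducible components of the common zero set of some sections of $L^\delta$. Let $S\subset X(\Kb)$ be a finite set of points of height at most $1/(\delta Q^B)$. Then there is a section of $L^{\delta Q^B}$ that vanishes on $S$, and such that the components of $X$ on which it vanishes identically have total degree at most $(\deg X)/Q$.
\end{lema}

\pruf Let $X'$ be the union of those components of $X$ that lie in the zero set of every section of $L^{\delta Q^B}$ vanishing on $S$. Taking a general section, it suffices to prove that $\deg X'\le(\deg X)/Q$. We suppose that $X'$ is nonempty. The implied constants below do not depend on $B$, so we may assume that $Q$ is large.

\underline{Choice of a prime}: Choose $Q^2$ primes $\ell\in[Q^{2\nu+2},2Q^{2\nu+2}]$ that split completely in $K$ and are of good reduction. We claim that one of them satisfies
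\begin{equation}\label{degree}
\deg\big(X'+A[\ell]\big)\ge\tfrac12\,\ell^{2g}\deg X'.
\end{equation}
Group the components of $X'$ into classes modulo torsion translation, and let $V$ represent a class. Its stabilizer $\Sigma$ is finite, since $A$ is simple. As $\Sigma=\bigcap_{y\in V}(V-y)$ is cut out by forms of degree at most $\deg V$, we have that $|\Sigma|\le(\deg V)^\nu$. Put
\[
\Omega=\{\xi\in A_{\rm tors}:V+\xi\subset X'\}.
\]
Since $\deg X'\ll\delta^g$, we have that $\log|\Omega|\ll Q$. The class of $V$ contributes $|\Omega|\deg V/|\Sigma|$ to $\deg X'$, and $|\Omega+A[\ell]|\deg V/|\Sigma|$ to $\deg(X'+A[\ell])$.

Let $\pi_\ell$ be the projection of $A_{\rm tors}$ that forgets the $\ell$-primary component. Then $|\Omega+A[\ell]|\ge\ell^{2g}|\pi_\ell\Omega|$. The Loomis--Whitney inequality gives $\prod_\ell|\pi_\ell\Omega|\ge|\Omega|^{Q^2-1}$. So the average of $|\pi_\ell\Omega|/|\Omega|$ over our primes is at least $|\Omega|^{-1/Q^2}\ge1/2$. Summing over the classes proves the claim.

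We fix such an $\ell$. Put $t=Q^2$ and $b=2g(2\nu+2)+1$, and choose a square $m\in[\delta Q^b,4\delta Q^b]$. Then $t\ge C_1\log(2tm)$. We take $B$ so large that $\ell^2tm\le\delta Q^B$.

\underline{Upper bound}: The points of $[\ell]S$ have height at most $1/(tm)$. Lemma \ref{inseparable}, Proposition \ref{product} and \eqref{chardin} give
\begin{equation}\label{up}
H([\ell]S,tm)\ll t^\nu H(S,\ell m)\ll Q^{2\nu}(\ell m)^d\deg X.
\end{equation}

\underline{Lower bound}: A translate of $L^\delta$ differs from $L^{\delta+1}$ by a translate of $L$, which is very ample. So each translate of $X'$ is a union of components of a zero set of sections of $L^{\delta+1}$. By Lemma \ref{isolated}, a general zero-dimensional linear section of $X'+A[\ell]$ imposes independent conditions in some degree $\ll\ell^{2g}\delta\ll m/Q$. Put $k=tm-1$. Lemma \ref{slicing} and \eqref{degree} give
\[
H\big(X'+A[\ell],\ell^2k\big)\gg\ell^{2g}(\ell^2k)^d\deg X'.
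\]
On the other hand, $[\ell]_*L^{\ell^2k}$ is the direct sum of the $L^k\otimes P$, where $P$ runs through the $\ell$-torsion of $\mathrm{Pic}^0(A)$. Multiplying by general sections of $L\otimes P^{-1}$, we see that the left hand side is at most $\ell^{2g}H([\ell]X',k+1)$. Finally, a section of $L^{tm}$ vanishing on $[\ell]S$ vanishes on $[\ell]X'$, because its pull-back has degree at most $\delta Q^B$. Hence
\begin{equation}\label{down}
H([\ell]S,tm)\ge H([\ell]X',tm)\gg(\ell^2m)^d\deg X'.
\end{equation}

From \eqref{up} and \eqref{down} we obtain that $\deg X'\ll Q^{2\nu}\ell^{-d}\deg X\le Q^{-2}\deg X$. \fin

\subsection{Counting and independence}

\begin{lema}\label{count}
Let $\eta>0$, and let $\delta$ be a sufficiently large integer in terms of $\eta$. If an irreducible subvariety $V$ is contained in a divisor of $L^\delta$, then $V$ has at most $\delta^{(1+\eta)\dim V}\deg V$ points of height at most $\delta^{-1-\eta}$.
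\end{lema}

\pruf Suppose that $\dim V\ge1$, and let $S$ be a finite set of such points. By B\'ezout's theorem and induction on the dimension, it suffices to find a section of degree at most $\delta^{1+\eta}$ that vanishes on $S$ but not on $V$. Assume that there is none.

Put $Q=\lfloor\delta^{\eta/(Bg)}\rfloor$. For $0\le j\le g-1$, let $W_j$ be the common zero set of the sections of degree $\delta Q^{Bj}$ that vanish on $V$. Let $d_j$ be the largest dimension of a component of $W_j$ containing $V$. Then $g-1\ge d_0\ge\dots\ge d_{g-1}\ge1$, so $d_j=d_{j+1}$ for some $j$. Hence $W_j$ and $W_{j+1}$ have a common component $X\supset V$. Lemma \ref{cut} provides a section of degree $\delta Q^{B(j+1)}$ that vanishes on $S$ but not on $X$. By our assumption it vanishes on $V$, hence on $W_{j+1}$. This is a contradiction. \fin

\begin{lema}\label{independence}
Let $\eps\in(0,1)$, and let $M$ be a sufficiently large real number in terms of $\eps$. If $S$ consists of $M^g$ points of height at most $M^{-1-\eps}$, then $H(S,m)\ge|S|/2$ for all $m\ge M^{1+\eps}$.
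\end{lema}

\pruf For $1\le j\le g$, put $\eps_j=\frac\eps2(3gB+2)^{j-g}$ and $\delta_j=\lfloor M^{1+\eps_j}\rfloor$. We construct sections $s_j$ of degree at most $\delta_j$, and subsets $S_j\subset S$ with $|S\setminus S_j|=o(M^g)$, such that the zero set $W_j$ of $s_1,\dots,s_j$ contains $S_j$ and has dimension $g-j$ at each point of $S_j$. Linear algebra provides $s_1$, with $S_1=S$.

Let $j<g$, and let $X$ be the union of the components of $W_j$ that meet $S_j$. It has pure dimension $g-j$ and degree $\ll\delta_j^j$. We apply Lemma \ref{cut} with $Q=\lceil M^{3g\eps_j}\rceil$, noting that $\delta_jQ^B\le\delta_{j+1}$. We obtain a section $s_{j+1}$ vanishing on $S_j$, such that the union $X'$ of the components of $X$ on which it vanishes has degree $\ll\delta_j^j/Q$. These components lie in the divisor of $s_1$. So Lemma \ref{count}, with $\delta=\delta_j$ and $\eta=\eps_j/2$, gives
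\[
|S\cap X'|\ll M^{(1+2\eps_j)g}/Q\le M^{g-g\eps_j}.
\]
We may therefore take $S_{j+1}=S_j\setminus X'$.

The points of $S_g$ are isolated in $W_g$. By Lemma \ref{isolated}, they impose independent conditions in degree $\nu\delta_g\le M^{1+\eps}$. \fin

\noindent\textbf{Proof} of Proposition \ref{criterion}: Choose a square $t\ge3C_1/(\kappa\eps)$, and let $\beta<\frac14(2t)^{-\nu}$ be small. Suppose that the set of embeddings has measure at least $\kappa$. Since $\rho(\iota S,u)\ge1$, we have that $|S|\ge1/\beta$. After decreasing $M$, we may suppose that $|S|=M^g$. Then $M\ge\beta^{-1/g}$ is as large as we wish.

Choose a square $m\in[M^{1+\eps/2},4M^{1+\eps/2}]$. Then $2tm\le M^{1+\eps}$, and $\kappa tu\ge C_1\log(2tm)$. Lemma \ref{independence} (for $\eps/2$) and Proposition \ref{product} give
\[
|S|/2\le H(S,tm)\le2(2t)^\nu\beta|S|,
\]
contradicting the choice of $\beta$. \fin

\section{Galois orbits and the $p$-division tower}

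We now assume the hypotheses of Theorem \ref{main}. Changing $L$, replacing $A$ by an isogenous variety, and replacing $K$ and $F$ by their composita with a number field affect only the constant $c$. So we may suppose that:
\begin{itemize}
\item $\End(A)$ is the ring of integers $O_E$, and $L$ is as in Section \ref{global};
\item the Frobenius endomorphism of the reduction at $v$ is $[p^a]$, for some $a\ge1$;
\item the Frobenius at $v$ is central in $\Gal(F/K)$.
\end{itemize}
Implied constants may now depend on $A,L,K,v$ and $F$, but never on the point $x$.

Put $T=T_pA$, $\cG=\Gal(\Kb/F)$ and $F_r=F(A[p^r])$. Let $\cG(r)=\Gal(\Kb/F_r)$ for $0\le r\le\infty$. We denote by $G_K$, $G$ and $G(r)$ the images in $GL(T)$ of $\Gal(\Kb/K)$, $\cG$ and $\cG(r)$. For an embedding $\iota$ above $v$, let $I_\iota$ be the image of its inertia group. Since $F/K$ is unramified at $v$, we have that $I_\iota\subset G$. Let $\fg$ be the intersection of the Lie algebra \eqref{lie} with $\End(T)$, and let $\ii_\iota=\Lie(I_\iota)\cap\End(T)$.

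\subsection{Inertia}

\begin{lema}\label{span}
The lattices $\ii_\iota$ span $\fg\otimes\Q_p$. In particular, $G$ is open in $G_K$.
\end{lema}

\pruf The span is stable under conjugation by $G_K$, so it is an ideal. It is therefore a sum of some of the factors in \eqref{lie}. Each $V_\lambda$ is Hodge--Tate at $v$, with weights in $\{0,1\}$ (\cite{Ta}). Both weights occur, because $V_\lambda\cong V_\lambda^*(1)$. So $\ii_\iota$ does not act on $V_\lambda$ by elements of $\Q_p$, and the factor $\mathfrak{sp}(V_\lambda)$ occurs. The determinant of $V_pA$ is infinitely ramified at $v$, so the scalars occur as well. \fin

We fix $r_0\ge2$ such that, for all $r\ge r_0$ and all $\iota$,
\[
G(r)=\exp(p^r\fg),\qquad I_\iota\cap G(r)=\exp(p^r\ii_\iota).
\]

\begin{lema}\label{sen}
Let $n$ be sufficiently large, let $r\ge n$, and put $l=(4g^2+1)n$. For every $\iota$ above $v$, every $\sigma\in I_\iota\cap G(r)$ and every $z\in F_{r+n}$ that is integral at $\iota$, we have that $\ord\iota(\sigma z-z)\ge p^{-l}$.
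\end{lema}

\pruf Write $I=I_\iota$ and $I(j)=I\cap G(j)$, and let $e$ be the absolute ramification index of $v$. Sen's theorem \cite{Sen} provides a constant $c_0$ such that the upper ramification groups satisfy
\[
I^{je+c_0}\subset I(j)\subset I^{je-c_0}
\]
for all large $j$. Let $\bar I=I/I(r+n)$ and $u=re-c_0$. The image of $\sigma$ lies in $\bar I^u$, which is the lower ramification group of index
\[
\psi(u)=\int_0^u[\bar I:\bar I^w]\,dw\ \ge\ [\bar I:\bar I^{u-1}]\ \ge\ [I:I(r-c_1)].
\]
Here $c_1$ is an integer with $c_1e\ge2c_0+1$. A uniformizer of the corresponding local field has valuation $1/(e|\bar I|)$. Hence
\[
\ord\iota(\sigma z-z)\ge\frac1{e\,[I(r-c_1):I(r+n)]}\gg p^{-4g^2n}.\qquad\blacksquare
\]

\begin{lema}\label{large}
There is $\kappa\in(0,1)$ with the following property. Let $r>n\ge r_0$, and let $\Omega$ be a quotient of exponent exactly $p^n$ of the abelian group $G(r)/G(r+n)$. For a set of $\iota$ of measure at least $\kappa$, the image of $I_\iota\cap G(r)$ in $\Omega$ has $\gg p^n$ elements.
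\end{lema}

\pruf The exponential identifies $G(r)/G(r+n)$ with $\fg/p^n\fg$, and the image of $I_\iota\cap G(r)$ with that of $\ii_\iota$. Fix one of these lattices, $\ii$. The others are the $\gamma\ii\gamma^{-1}$, where $\gamma\in G_K$ is distributed according to Haar measure. By Lemma \ref{span}, there are $\gamma_1,\dots,\gamma_k\in G_K$ and an integer $c_2$ with $\sum_j\gamma_j\ii\gamma_j^{-1}\supset p^{c_2}\fg$. The same inclusion holds for $\gamma\gamma_1,\dots,\gamma\gamma_k$, for every $\gamma\in G_K$. So one of these $k$ conjugates of $\ii$ has image of exponent at least $p^{n-c_2}$. We may take $\kappa=1/(2k)$. \fin

\subsection{Conjugates that differ by torsion}

Let $\cR=\End_{O_E}(T)$. For a finite subset $\Xi\subset A[p^\infty]$, we denote by $\langle\Xi\rangle$ the $\cR$-submodule that it generates. The finite $\cR$-submodules are the groups $\bigoplus_\lambda A[\lambda^{k_\lambda}]$. They are defined over $K$, and the quotient of $A[p^\infty]$ by any of them is isomorphic to $A[p^\infty]$ as an $\cR$-module.

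\begin{lema}\label{orbits}\leavevmode
\begin{enumerate}
\item For $\xi\in A[p^\infty]$ and $r\ge r_0$, we have that $|G(r)\xi|\gg|p^r\langle\xi\rangle|$.
\item If a finite subgroup $\Gamma\subset A[p^\infty]$ is stable under an open subgroup $G_0\subset G$, then $|\langle\Gamma\rangle|\ll[G:G_0]\,|\Gamma|$.
\end{enumerate}
\end{lema}

\pruf For $X\in p^r\fg$, the element $\exp X$ fixes $\xi$ if and only if $X\xi=0$. Since the exponential preserves Haar measure, $|G(r)\xi|=|p^r\fg\,\xi|$. Now $\mathfrak{sp}(V_\lambda)y=V_\lambda$ for every nonzero $y\in V_\lambda$. By compactness of the set of primitive vectors of $T\cap V_\lambda$, there is a constant $c_3$ with $\fg\,\xi\supset p^{c_3}\langle\xi\rangle$ for all $\xi$. This proves (1).

For (2), fix $j$ with $p^j>[E:\Q]$. For each $\lambda$, consider the elements of $\Gamma$ whose $\lambda$-component has order at most $p^{-j}$ times the largest order that occurs in $\Gamma$. They make up a proportion at most $p^{-j}$ of $\Gamma$. So some $\xi\in\Gamma$ avoids all these sets, and then $|\langle\xi\rangle|\gg|\langle\Gamma\rangle|$. The orbit $G\xi$ is contained in $[G:G_0]$ conjugates of $\Gamma$, and we conclude by (1). \fin

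Let $x\in A(\Kb)$ and $D=[F(x):F]$. Let $\cG_0\subset\cG$ be the stabilizer of the coset $x+A[p^\infty]$, and let $G_0$ be its image in $G$. We call \emph{level} of $x$ the least integer $s\ge r_0$ such that $G(s)\subset G_0$.

\begin{prop}\label{kummer}
Let $s$ be the level of $x$, and let $0\le r\le s$. There is an isogeny $\phi:A\to A'$ over $F_r$, defined over $K$ if $r=0$, such that the orbit $Y=\cG(r)\,\phi(x)$ has the following properties.
\begin{enumerate}
\item The stabilizer of $\phi(x)$ is $\cG(r)\cap\cG_0$, and $[p^k]$ is injective on $Y$ for every $k$.
\item $|Y|\deg\phi\ll p^{8g^2(s-r)}D$.
\end{enumerate}
\end{prop}

\pruf Consider the cocycle $\alpha:\cG_0\to A[p^\infty]$ given by $\alpha(\sigma)=\sigma x-x$. Its restriction to $\cG_0\cap\cG(\infty)$ is a homomorphism, whose image $\Gamma$ is a finite group stable under $G_0$. Put $D_\infty=[\cG(\infty):\cG_0\cap\cG(\infty)]$. Then
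\begin{equation}\label{D}
D=[\cG:\cG_0]\,|\alpha(\cG_0)|=D_\infty\,[G:G_0]\,|\alpha(\cG_0)|.
\end{equation}
The group $G(s)$ contains the scalar $1+p^s$. Choose a lift $\zeta\in\cG_0$ of it and put $\xi=\alpha(\zeta)$. As in Sah's lemma, comparing $\alpha(\sigma\zeta)$ with $\alpha(\zeta\sigma)$ gives
\begin{equation}\label{sah}
p^s\alpha(\sigma)\equiv(\sigma-1)\xi\mod\Gamma\qquad(\sigma\in\cG_0).
\end{equation}
We define
\[
\cH=\cG(r)\cap\cG_0,\qquad\Theta_0=\langle\Gamma\rangle+p^s\langle\xi\rangle,\qquad\Theta=[p^{2(s-r)}]^{-1}\Theta_0.
\]
Elements of $G(r)$ lie in $1+p^r\cR$. So for $\sigma\in\cH$, equation \eqref{sah} gives $p^{2s-r}\alpha(\sigma)\in\Theta_0$, that is, $p^r\alpha(\sigma)\in\Theta$. Hence $G(r)$ fixes $\alpha(\sigma)$ modulo $\Theta$, and $\alpha$ induces a homomorphism $\cH\to A[p^\infty]/\Theta$. It follows that
\[
\Gamma':=\Theta+\alpha(\cH)
\]
is a finite subgroup stable under $G(r)$. If $r=0$, it equals $\Theta$, which is defined over $K$. Let $\phi$ be the quotient by $\Gamma'$. If $\sigma\in\cG(r)$ moves $\phi(x)$ by a point of $p$-power order, then $\sigma\in\cH$, and so $\sigma$ fixes $\phi(x)$. This proves (1).

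Let $\cH'=\{\sigma\in\cH:\alpha(\sigma)\in\Theta\}$. This subgroup has index $[\Gamma':\Theta]$ in $\cH$ and contains the stabilizer of $x$ in $\cH$. Therefore
\begin{equation}\label{index}
|\alpha(\cH)|=[\Gamma':\Theta]\,|\alpha(\cH')|.
\end{equation}
To bound the last factor from below, choose $\xi'$ with $p^s\xi'=\xi$, and work modulo $\langle\Gamma\rangle$. The cocycle $\alpha(\sigma)-(\sigma-1)\xi'$ then factors through $G_0$, and it is killed by $p^s$ because of \eqref{sah}. Its restriction to $G(s)$ is thus a homomorphism. It vanishes on $G(2s)$, which consists of $p^s$-th powers of elements of $G(s)$. So $\cG_0\cap\cG(2s)\subset\cH'$, and the image of $\alpha(\cH')$ modulo $\langle\Gamma\rangle$ contains $G(2s)\xi'-\xi'$. By Lemma \ref{orbits} (1), applied in $A[p^\infty]/\langle\Gamma\rangle$, this image has $\gg[\Theta_0:\langle\Gamma\rangle]$ elements. Moreover, $\alpha(\cH')$ is a union of cosets of $\Gamma$. Using Lemma \ref{orbits} (2), we obtain that
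\[
|\alpha(\cH')|\gg|\Gamma|\,[\Theta_0:\langle\Gamma\rangle]\gg\frac{|\Theta_0|}{[G:G_0]}.
\]
Since $|\Theta|=p^{4g(s-r)}|\Theta_0|$, equation \eqref{index} gives
\[
\deg\phi=|\Gamma'|\ll p^{4g(s-r)}\,[G:G_0]\,|\alpha(\cG_0)|.
\]
Finally, $|Y|=[\cG(r):\cH]\le[G(r):G(s)]\,D_\infty\le p^{4g^2(s-r)}D_\infty$. Together with \eqref{D}, this proves (2). \fin

\subsection{Lower bounds for the height}

\noindent\textbf{Proof} of Theorem \ref{main}: Fix $\eta\in(0,1)$ and put
\[
\eps_0=\frac1{(17g^2+1/\eta)\log p}\le2\eta.
\]
Let $\kappa$ be as in Lemma \ref{large}. Let $\beta$ be given by Proposition \ref{criterion} for $v$, $\eps_0$ and $\kappa$, and put $b=\lceil2/\beta\rceil$. Let $n_0$ be a sufficiently large integer in terms of these data. For a non-torsion point $x$ of degree $D$ over $F$, we put
\[
n=n_0+\Big\lceil\frac{\eta\log D}{\log p}\Big\rceil,\qquad M^g=p^{17g^2n}D.
\]
Then $n\ge\eps_0\log M$. We will construct a nonempty set $S\subset A(\Kb)$ such that
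\begin{equation}\label{goal}
|S|\le M^g,\qquad\max_{y\in S}\hh(y)\le p^{12g^2n}\,\hh(x),\qquad\rho(\iota S,n)\le\beta|S|,
\end{equation}
where the last inequality holds for a set of embeddings of measure at least $\kappa$. Proposition \ref{criterion} then gives $p^{12g^2n}\hh(x)>M^{-1-2\eta}$. As $p^n\le p^{n_0+1}D^\eta$ and $\eta$ is arbitrary, this proves the theorem.

We will take $S=\phi^{-1}S'$, where $\phi$ is given by Proposition \ref{kummer}. The variety $A'$ also has good supersingular reduction above $v$. By Lemma \ref{pullback}, it suffices to check the last inequality of \eqref{goal} for $S'$. Let $s$ be the level of $x$.

\medskip
\underline{Low level}: Suppose that $s\le2n$. We apply Proposition \ref{kummer} with $r=0$. Let $\varphi\in\Gal(\Kb/K)$ restrict on $F$ to the Frobenius at $v$. The sets $\varphi^{-i}Y$ do not depend on the choice of $\varphi$, because $Y$ is an orbit of $\cG$. We put
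\[
S'=\bigcup_{i=0}^{b-1}[p^{2n+ai}]\,\varphi^{-i}Y.
\]
The $b$ sets in this union have different heights, since $x$ is not torsion. So $|S'|=b|Y|$ and $|S|\ll b\,p^{16g^2n}D$. The heights on $S$ are at most $p^{4n+2ab}\hh(x)$. This gives the first two inequalities of \eqref{goal}.

Fix any $\iota$ above $v$. Since Frobenius is central in $\Gal(F/K)$, we may take $\varphi$ to be a Frobenius element at $\iota$. For $y\in Y$, let $e(y)$ be the absolute ramification index of $K_v(\iota y)$. We distinguish two kinds of points.

Suppose that $e(y)\le p^n$. The special fiber of $A'$ has no geometric point of order $p$. So there is a unique torsion point $\tilde y$ of order prime to $p$ with the same reduction as $y$. It is unramified, and $\varphi\tilde y=p^a\tilde y$. Hence $\varphi^{-i}y$ and $\varphi^{-i}\tilde y$ are congruent modulo $p^{1/e(y)}$, and Lemma \ref{pushforward} (1) gives
\[
p^{2n+ai}\varphi^{-i}y\ \equiv\ p^{2n+ai}\varphi^{-i}\tilde y\ =\ p^{2n}\tilde y\mod p^n.
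\]
The points of $S'$ arising from such $y$ fall into at most $|Y|$ classes modulo $p^n$. They contribute at most $|Y|$ to $\rho(\iota S',n)$.

The remaining points of each $\varphi^{-i}Y$ form orbits under inertia. Let $U$ be such an orbit, with ramification index $e>p^n$. Then $|U|\gg e$. The module $\cM(\iota U)$ is contained in the span of the vectors of conjugates of the powers $\pi^j$ of a uniformizer $\pi$. These vectors have valuation at least $p^{-n}$ when $j\ge ep^{-n}$. So $\rho(\iota U,p^{-n})\le\lceil ep^{-n}\rceil\ll p^{-n}|U|$, and Lemma \ref{pushforward} (2) gives
\[
\rho\big(\iota[p^{2n+ai}]U,n\big)\ll n^gp^{-n}|U|.
\]
Adding up, we obtain that $\rho(\iota S',n)\le\big(1/b+O(n^gp^{-n})\big)|S'|\le\beta|S'|$.

\medskip
\underline{High level}: Suppose that $s>2n$. We apply Proposition \ref{kummer} with $r=s-n$. With $l=(4g^2+1)n$, we put
\[
S'=[p^{l+n}]Y.
\]
Then $|S'|=|Y|$, and the first two inequalities of \eqref{goal} are clear.

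The group $\Omega=G(r)/(G(r)\cap G_0)$ is a quotient of $G(r)/G(s)$. Its exponent is exactly $p^n$, because $G(s-1)\not\subset G_0$. Let $F'\subset F_s$ be the extension of $F_r$ with group $\Omega$, and let $F''=F_r(\phi(x))$. By Proposition \ref{kummer} (1), we have that $F'\subset F''$.

Let $\iota$ be one of the embeddings provided by Lemma \ref{large}. It defines a discrete valuation ring in $F_r$, over which $A'$ extends to an abelian scheme. Let $R'$ and $R''$ be the integral closures of this ring in $F'$ and $F''$. The module $\cM(\iota Y)$ is contained in the span of the vectors $(\iota\tau z)_\tau$, where $z\in R''$ and $\tau$ runs through the $F_r$-embeddings of $F''$. The ring $R''$ is free over the semilocal Dedekind ring $R'$, of rank $|Y|/|\Omega|$. By Lemma \ref{sen}, for $z\in R'$ the vector $(\iota\tau z)_{\tau\in\Omega}$ is constant modulo $p^{p^{-l}}$ on each coset of the image of $I_\iota\cap G(r)$. There are $\ll p^{-n}|\Omega|$ such cosets. Hence $\rho(\iota Y,p^{-l})\ll p^{-n}|Y|$. By Lemma \ref{pushforward} (2),
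\[
\rho(\iota S',n)\ll n^gp^{-n}|S'|,
\]
and this gives the last inequality of \eqref{goal}. \fin

\noindent\textbf{Proof} of Corollary \ref{obstruction}: Fix $\eta>0$. Replacing the section by a fixed power, we may suppose that $L$ is as in Section \ref{global} and that $\delta$ is large. Suppose that $\hh(x)\le\delta^{-1-\eta}$. The conjugates of $x$ over $F$ all lie on the divisor of the section, which has degree $\ll\delta$. Applying Lemma \ref{count} to its components, we find that $[F(x):F]\ll\delta^{(1+\eta)g}$. We conclude by Theorem \ref{main}. \fin

\section{Hecke eigencomponents on modular curves}

\noindent\textbf{Proof} of Theorem \ref{modular}: Let $A_f\subset J_0(N)$ be the abelian subvariety attached to $f$. It has dimension $d_f$. Since $N$ is squarefree, $A_f$ is semistable, and its geometric endomorphism algebra is the coefficient field of $f$ (\cite{Ri1}). This field is totally real, so $A_f$ has maximal monodromy at every prime (\cite{Ri2}). The operator $T_p$ vanishes on $A_f$. By the Eichler--Shimura relation, the square of Frobenius on the reduction of $A_f$ at $p$ is $[-p]$. Hence this reduction is supersingular.

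A fixed positive multiple $k$ of the projector onto the orbit of $f$ is a homomorphism $J_0(N)\to A_f$ defined over $\Q$. So $kZ_{[f]}$ is represented by a point of $A_f$ of degree at most $D$. We apply Theorem \ref{main} with $F=K=\Q$.

To see that the exponent is optimal, fix a non-torsion algebraic point $x_1$ of $A_f$, and choose $x_m\in A_f(\overline\Q)$ with $mx_m=x_1$. Then $x_m$ has degree $\ll m^{2d_f}$ and height $m^{-2}h_{NT}(x_1)$. Since $X_0(N)$ has a rational cusp, $x_m$ is represented by a divisor over $\Q(x_m)$. \fin

\begin{ex}
For $N=23$, the Hecke algebra tensored with $\Q$ is $\Q(\sqrt5)$. Write $\eta(z)^2\eta(23z)^2=\sum b_nq^n$. Euler's pentagonal number theorem gives $b_{43}=b_{86}=0$. So the image of this form under $T_{43}$ is $O(q^3)$. The space $S_2(\Gamma_0(23))$ has a basis with orders of vanishing $1$ and $2$, hence $T_{43}=0$. We conclude that every non-torsion point of degree $D$ on $J_0(23)$ has height at least $c(\eps)D^{-1/2-\eps}$.
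\end{ex}

\section{Appendix: Hilbert functions}

We work over an algebraically closed field of characteristic zero. For a reduced closed subset $X\subset\PP^\nu$, we denote by $H(X,m)$ its Hilbert function. If $X$ has pure dimension $d$, then Chardin's theorem \cite{Ch} states that
\begin{equation}\label{chardin}
H(X,m)\le\binom{m+d}{d}\deg X.
\end{equation}
A finite set $P$ imposes independent conditions in degree $m$ if $H(P,m)=|P|$; the same then holds in all higher degrees. The next two lemmas are variants of results of Chardin and Philippon \cite{CP}. We include short proofs of the forms that we use.

\begin{lema}\label{isolated}\leavevmode
\begin{enumerate}
\item The isolated points of the common zero set of a family of forms of degree at most $\delta$ impose independent conditions in degree $\nu\delta$.
\item If each of $P_1,\dots,P_k$ imposes independent conditions in degree $m$, then their union does so in degree $k(m+1)$.
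\end{enumerate}
\end{lema}

\pruf Let $\mathfrak b$ be the ideal sheaf generated by the forms, and let $\mathcal J$ be the multiplier ideal of $\mathfrak b^\nu$. By Skoda's theorem, $\mathcal J\subset\mathfrak b$, so $\mathcal J$ and $\mathfrak b$ have the same zero set. Nadel vanishing gives $H^1(\PP^\nu,\mathcal J(\nu\delta))=0$. (See \cite{Laz}, Sections 9.4 and 9.6.) Hence the forms of degree $\nu\delta$ surject onto the sections of $(\mathcal O/\mathcal J)(\nu\delta)$, which proves (1).

Adding one point to $P_j$ gives a set that imposes independent conditions in degree $m+1$. So for each point $y$ of the union, there is a form of degree $m+1$ that vanishes on $P_j\setminus\{y\}$ but not at $y$. The product of these forms over $j$ proves (2). \fin

\begin{lema}\label{slicing}
Let $X$ have pure dimension $d$. Suppose that its intersection with a general linear subspace of codimension $d$ imposes independent conditions in degree $r$. Then, for all $m\ge r$,
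\[
H(X,m)\ge\binom{m-r+d}{d}\deg X.
\]
\end{lema}

\pruf For $d=0$ this is the hypothesis. If $d\ge1$ and $\Pi$ is a general hyperplane, then $H(X,j)-H(X,j-1)\ge H(X\cap\Pi,j)$. We sum over $r\le j\le m$ and use induction on $d$. \fin

\end{document}
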